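\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{letterlemma}{Lemma}
\renewcommand{\theletterlemma}{\Alph{letterlemma}}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Projections onto Bergman spaces]{Bergman spaces of smooth convex domains need not be complemented in $L^p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider the problem of whether the Bergman space $A^p(\Omega)$ of a pseudoconvex domain is the range of a bounded projection on $L^p(\Omega)$. For each $n\ge3$ we construct a bounded convex Reinhardt domain in $\C^n$ with $C^\infty$ boundary such that, for $p>\frac{3n-2}{n-2}$, the space $A^p(\Omega)$ is not even isomorphic to a complemented subspace of an $L^p$-space. In contrast, the monomial basis projection of Chakrabarti and Edholm is bounded on every pseudoconvex Reinhardt domain in $\C^2$ for all $1<p<\infty$. On such domains in $\C^n$, a bounded projection always exists if $1\le p<2+n^{-2}$.
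\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\Omega$ be a domain in $\C^n$ and $1\le p<\infty$. The Bergman space $A^p(\Omega)$ consists of the holomorphic functions in $L^p(\Omega)$, taken with respect to the Lebesgue measure $dm$. Two basic questions are whether some bounded projection maps $L^p(\Omega)$ onto $A^p(\Omega)$, and whether $A^p(\Omega)$ is isomorphic to $\ell^p$. By an argument of Lindenstrauss and Pe\l czy\'nski~\cite{LP}, the first property implies the second whenever $A^p(\Omega)$ is infinite dimensional.

The obvious candidate is the Bergman projection. It is bounded for all $1<p<\infty$ on smooth bounded domains which are strongly pseudoconvex~\cite{PS}, or convex and of finite type~\cite{MS}. It is unbounded for certain $p$ on the Lie ball~\cite{BB}, on worm domains~\cite{BS} and on some non-smooth Reinhardt domains~\cite{EM,Z1}; see the survey~\cite{Z2}. These results concern one particular operator, and do not exclude other projections.

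Indeed, a replacement is available on Reinhardt domains, that is, on domains invariant under the rotation of each coordinate. For $1<p<\infty$, Chakrabarti and Edholm~\cite{CE} introduced the monomial basis projection
$$
P_{p,\Omega}f=\sum_{\alpha\in\Z^n:\ z^\alpha\in A^p(\Omega)}\frac{z^\alpha}{\|z^\alpha\|_p^p}\int_\Omega f(\zeta)\,\overline{\zeta^\alpha}\,|\zeta^\alpha|^{p-2}\,dm(\zeta).
$$
The sum is finite when $f$ is a trigonometric polynomial in the angular variables, and we call $P_{p,\Omega}$ bounded if it extends continuously from these functions to $L^p(\Omega)$. It was proved in \cite{CE} that $P_{p,\Omega}$ is bounded for all $1<p<\infty$ on monomial polyhedra, such as the Hartogs triangle, where the Bergman projection is not. The case of a general pseudoconvex Reinhardt domain was left open.

Our first result gives a negative answer to all of these questions.

\begin{theorem}\label{T1}
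For each $n\ge3$ there exists a bounded convex complete Reinhardt domain $\Omega\subset\C^n$ with $C^\infty$ boundary such that, if
$$
\frac{3n-2}{n-2}<p<\infty,
$$
then $A^p(\Omega)$ is not isomorphic to a complemented subspace of $L^p(\nu)$ for any measure~$\nu$. In particular, $A^p(\Omega)$ is neither complemented in $L^p(\Omega)$ nor isomorphic to $\ell^p$.
\end{theorem}

The range is $p>7$ in $\C^3$, and every $p>3$ is covered in high dimensions. The boundary of $\Omega$ is strongly convex outside one circle. It follows that $P_{p,\Omega}$ is unbounded for these $p$. So is the Bergman projection, also for the conjugate exponents, although it preserves the $L^2$-Sobolev spaces of every smooth bounded convex domain~\cite{BoS}. We know of no earlier pseudoconvex domain with an uncomplemented Bergman space, and of no earlier smooth bounded convex domain on which the Bergman projection is unbounded for some $1<p<\infty$.

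Among pseudoconvex Reinhardt domains, three is the least dimension in which this can happen. No boundedness or regularity is assumed in the next two results.

\begin{theorem}\label{T2}
Let $\Omega\subset\C^2$ be a pseudoconvex Reinhardt domain and $1<p<\infty$. Then $P_{p,\Omega}$ is a bounded projection of $L^p(\Omega)$ onto $A^p(\Omega)$, and its norm has a bound depending on $p$ only.
\end{theorem}

\begin{theorem}\label{T3}
Let $\Omega\subset\C^n$ be a pseudoconvex Reinhardt domain and $1\le p<2+n^{-2}$. Then there exists a projection of $L^p(\Omega)$ onto $A^p(\Omega)$ whose norm has a bound depending on $n$ and $p$ only.
\end{theorem}

In both cases $A^p(\Omega)$ is finite dimensional or isomorphic to $\ell^p$. For $n\ge3$ we do not decide what happens when $2+n^{-2}\le p\le\frac{3n-2}{n-2}$.

The method has features in common with the work of Pel\'aez, R\"atty\"a and Wu~\cite{PRW} on integration operators mapping into $H^\infty$. They choose a pairing adapted to the exponent and to the weight, and control its reproducing kernel by comparing the moments of the weight with its tails. Their necessary conditions come from averaging over rotations, splitting into blocks adapted to the weight, and using non-negative coefficients. Here the caps of a convex set play a role similar to that of the tails. Adapted pairings yield Theorems~\ref{T2} and~\ref{T3}, while rotation averages of blocks with non-negative coefficients yield Theorem~\ref{T1}.

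Several ideas are borrowed. The exponent $\frac{3n-2}{n-2}$ is the one found by B\'ekoll\'e and Bonami~\cite{BB} for the Bergman projection of the tube over the light cone, and our blocks are the Whitney cells of that cone used in~\cite{BBGR}. Averaging a projection over a compact group is a classical device~\cite{R}, and the passage to disjoint supports in Lemma~\ref{L:average} is in the spirit of Dor~\cite{Dor}. The use of caps is familiar from~\cite{BL}, and the relation between polar volumes and Bergman kernels from~\cite{N}.

As for notation, $A\lesssim B$ means $A\le cB$ with a constant $c$ which depends only on the dimension and on the fixed numerical parameters, and not on the domain. We write $A\asymp B$ if $A\lesssim B\lesssim A$. The volume of $E\subset\R^n$ is $|E|$, the measure $d\theta$ on $\T^n$ has mass one, $R_\theta$ is the rotation by $\theta$, and $\one=(1,\dots,1)$.

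\section{Logarithmic coordinates and basic results}

We will use the following two classical results, see \cite{J} and \cite{Pe}.

\begin{letterlemma}\label{LA}
\begin{itemize}
\item[(i)] Each non-empty bounded open convex set in $\R^n$ has an affine image which contains $B(0,1)$ and is contained in $B(0,n)$.
\item[(ii)] Each infinite dimensional complemented subspace of $\ell^p$, $1\le p<\infty$, is isomorphic to $\ell^p$.
\end{itemize}
\end{letterlemma}

From now on $\Omega$ is a pseudoconvex Reinhardt domain. Its logarithmic image
$$
\Lambda=\{x\in\R^n:(e^{x_1},\dots,e^{x_n})\in\Omega\}
$$
is open and convex. We identify $L^p(\Omega)$ with $L^p(\Lambda\times\T^n)$ by means of the isometry $f\mapsto(2\pi)^{n/p}e^{2\one\cdot x/p}f(e^{x+i\theta})$. Then $z^\alpha$ becomes a constant multiple of
$$
e_\alpha(x,\theta)=e^{\xi_\alpha\cdot x/p}e^{i\alpha\cdot\theta},\qquad \xi_\alpha=p\alpha+2\one.
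$$
Let $X^p$ be the closed span of those $e_\alpha$ which belong to $L^p$.

\begin{lemma}\label{L:basic}
Let $1\le p<\infty$. Then the following statements hold:
\begin{itemize}
\item[(i)] If $p\ge2$, then $A^p(\Omega)=X^p$. For every $p$, deleting the monomials which are not holomorphic in $\Omega$ is a projection of $X^p$ onto $A^p(\Omega)$ of norm at most $2^n$.
\item[(ii)] If $A^p(\Omega)$ is infinite dimensional and complemented in $L^p(\Omega)$, then it is isomorphic to $\ell^p$.
\end{itemize}
\end{lemma}

\begin{proof}
The Laurent terms $\int e^{-i\alpha\cdot\theta}R_\theta f\,d\theta$ of $f\in A^p(\Omega)$ belong to $A^p(\Omega)$, and their Fej\'er means converge to $f$. Hence $A^p(\Omega)$ is the closed span of the monomials it contains. Suppose that $\Omega$ meets $\{z_j=0\}$ and $z^\alpha\in L^p(\Omega)$. Then $p\alpha_j+2>0$. Thus $\alpha_j\ge-1$, and $\alpha_j\ge0$ if $p\ge2$. Deleting the terms with $\alpha_j=-1$ amounts to subtracting one Fourier coefficient in $\theta_j$, which is an operation of norm at most~$2$. This proves (i).

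For (ii) we follow \cite{LP}. Let $P$ be a bounded projection onto $A^p(\Omega)$. The unit ball of $A^p(\Omega)$ is equicontinuous on each Whitney cube of $\Omega$. By subdividing these cubes we find a countable partition whose averaging operator $E$ satisfies $\|Ef-f\|_p\le\|f\|_p/(2\|P\|)$ on $A^p(\Omega)$. Then $PE$ is invertible on $A^p(\Omega)$. Hence $A^p(\Omega)$ is isomorphic to a complemented subspace of $E(L^p)\cong\ell^p$, and Lemma~\ref{LA}(ii) applies.
\end{proof}

If $\Lambda$ contains a line, then $X^p=\{0\}$, so we exclude this case. Let $h(\xi)=\sup_{x\in\Lambda}\xi\cdot x$. Let $D$ be the set of $\xi\in\R^n$ such that $\xi\cdot u<0$ whenever $\Lambda$ contains a ray with direction $u$. It is a non-empty open convex cone, and $D\subset\{h<\infty\}\subset\overline D$. For $\xi\in D$ the caps
$$
\Lambda_t=\Lambda_t(\xi)=\{x\in\Lambda:\xi\cdot x>h(\xi)-t\},\quad t>0,
$$
are bounded, and we write $V(\xi)=|\Lambda_1(\xi)|$. The homothety of ratio $1/(2t)$ centered at a point of $\Lambda_{1/2}$ maps $\Lambda_t$ into $\Lambda_1$. Therefore
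\begin{equation}\label{doubling}
|\Lambda_t(\xi)|\le(2t)^nV(\xi),\quad t\ge1,
\end{equation}
which takes the place of the doubling hypothesis of \cite{PRW}. It follows that $e^{\xi\cdot x}$ is integrable over $\Lambda$ for $\xi\in D$. It is not integrable for $\xi\notin D$, because $\Lambda$ then contains a half-infinite cylinder on which $\xi\cdot x$ is bounded below. Thus $e_\alpha\in L^p$ if and only if $\xi_\alpha\in D$.

Our weight is the volume of the polar of $\Lambda$ with respect to $x\in\Lambda$,
\begin{equation}\label{w}
w(x)=|\{\xi:h(\xi)-\xi\cdot x\le1\}|=\frac1{n!}\int_De^{\xi\cdot x-h(\xi)}\,d\xi.
\end{equation}
An affine change of $x$ with linear part $A$ acts linearly on $\xi$, multiplies the volumes of caps by $|\det A|$, and divides $w$ by $|\det A|$. By Lemma~\ref{LA}(i), such a change moves any given point of $\Lambda$ to the origin in such a way that the polar $K=\{h\le1\}$ lies between two concentric balls of radii $1$ and $n$. We call this the \emph{normal position} at that point. Since $0\in K$, we have $|\xi|\le2n$ on $K$, and hence
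\begin{equation}\label{normal}
w(0)\asymp1,\qquad B\left(0,\tfrac1{2n}\right)\subset\Lambda,\qquad h(\xi)\ge\frac{|\xi|}{2n}.
\end{equation}
Each inequality that we prove in a special position is invariant under affine changes.

\section{Moments and kernels}

The moments of the weight $w^{-a}$ are
$$
Z_a(\xi)=\int_\Lambda e^{\xi\cdot x}w(x)^{-a}\,dx,\quad \xi\in D.
$$
The first lemma compares them with the volumes of caps.

\begin{lemma}\label{L:moments}
Let $a>-1/n$ and $\xi\in D$. Then
\begin{equation}\label{cap}
\int_{\Lambda_t}w^{-a}\,dx\lesssim t^{n(a+1)}V(\xi)^{a+1},\quad t\ge1,
\end{equation}
and $Z_a(\xi)\lesssim e^{h(\xi)}V(\xi)^{a+1}$. If $a\ge0$, then $Z_a(\xi)\asymp e^{h(\xi)}V(\xi)^{a+1}$.
\end{lemma}

\begin{proof}
Arrange first that $B(0,1)\subset\Lambda_t\subset B(0,n)$. On $\Lambda_t$ we have $w(x)\lesssim\dist(x,\partial\Lambda_t)^{-n}$. The points with $\dist(x,\partial\Lambda_t)<\delta<1$ lie outside $(1-\delta)\Lambda_t$, and so they form a set of volume $\lesssim\delta$. Hence $\int_{\Lambda_t}w^{-a}\,dx\lesssim|\Lambda_t|^{a+1}$ if $-1/n<a\le0$. Since $w\lesssim1$ on $B(0,\frac12)$, we also get $\int_{\Lambda_t}w^{-a}\,dx\gtrsim|\Lambda_t|^{a+1}$ if $a\ge0$. For $t=1$ this gives the lower bound for $Z_a$.

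Next, in the normal position at a point $x\in\Lambda_t$, half of the ball in \eqref{normal} lies in $\Lambda_t$. Thus $w(x)^{-1}\lesssim|\Lambda_t|$, and so $\int_{\Lambda_t}w^{-a}\,dx\lesssim|\Lambda_t|^{a+1}$ for $a\ge0$ as well. Now \eqref{cap} follows from \eqref{doubling}, and the upper bound for $Z_a$ follows from
\begin{equation}\label{layers}
Z_a(\xi)\le\sum_{t=1}^\infty e^{h(\xi)-t+1}\int_{\Lambda_t}w^{-a}\,dx.
\end{equation}
\end{proof}

If $\phi(\xi)=\int_{\R^n}e^{i\xi\cdot t}k(t)\,dt$ with $k\in L^1(\R^n)$, write $\|\phi\|_W=\|k\|_1$. By the Cauchy--Schwarz inequality, $\|\phi\|_W$ is dominated by the Sobolev norm $\|\phi\|_{H^s}$ for each $s>n/2$. For $c>0$, the Fourier multiplier $\alpha\mapsto\phi(c\xi_\alpha)$ on $\T^n$ equals $\int e^{2ic\one\cdot t}R_{cpt}\,k(t)\,dt$. Its norm on $L^q(\T^n)$ is therefore at most $\|\phi\|_W$ for all $1\le q\le\infty$.

Set $\phi_a=1/Z_a$ on $D$ and $\phi_a=0$ elsewhere. The next lemma is the kernel estimate behind Theorems~\ref{T2} and~\ref{T3}.

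\begin{lemma}\label{L:kernel}
Assume that either $a=n$, or $a=0$ and $n=2$. Then
$$
\left\|\xi\mapsto e^{\xi\cdot x}\phi_a(\xi)\right\|_W\lesssim w(x)^{a+1},\quad x\in\Lambda.
$$
\end{lemma}

\begin{proof}
In the normal position at $x$ we have to show that $\|\phi_a\|_W\lesssim1$. For $\xi\in D$, let
$$
G=\{y\in\Lambda:\xi\cdot y>-1\}=\Lambda_{h(\xi)+1},\qquad \rho=\rho(\xi)=\sup_{y\in G}|y|.
$$
By \eqref{normal}, $\rho\ge\frac1{2n}$ and $G$ contains a ball of radius $\gtrsim(1+h)^{-1}$ centered at $0$. Hence $|G|\gtrsim\rho(1+h)^{1-n}$, and \eqref{doubling} gives $V\gtrsim\rho(1+h)^{1-2n}$. Further, $\Lambda_t\subset tG$ for $t\ge1$, so that $|y|\le t\rho$ on $\Lambda_t$. By inserting the factor $|y|^k$ in \eqref{layers} and using Lemma~\ref{L:moments}, we obtain $|\nabla^kZ_a|\lesssim\rho^kZ_a$. Consequently,
\begin{equation}\label{derivatives}
|\nabla^k\phi_a|\lesssim\rho^k\phi_a\lesssim e^{-h/2}\rho^{k-a-1}\quad\text{on }D,\qquad k=0,1,\dots.
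\end{equation}
If $\xi_0\in\partial D$, then $\Lambda$ contains a ray from $0$ on which $\xi_0\cdot y\ge0$. Therefore $\rho(\xi)\to\infty$ as $\xi\to\xi_0$.

Let $a=n$. Then the derivatives of $\phi_n$ of order at most $n$ tend to zero at $\partial D$, and they are $\lesssim e^{-|\xi|/(4n)}$. Thus $\phi_n\in C^n(\R^n)$ and $\|\phi_n\|_W\lesssim\|\phi_n\|_{H^n}\lesssim1$.

Let now $a=0$ and $n=2$. By \eqref{derivatives}, $\phi_0$ is Lipschitz on $\R^2$, we have $\phi_0+|\nabla\phi_0|\lesssim e^{-h/2}$ almost everywhere, and $|\nabla^2\phi_0|\lesssim\rho$ on $D$. For an integer $t\ge1$ and an interior point $\xi$ of $tK$, put $d_t(\xi)=\dist(\xi,\partial(tK))$. Then $\xi\cdot y+d_t(\xi)|y|\le t$ for all $y\in\Lambda$. Hence $\xi\in D$ and
\begin{equation}\label{rho}
\rho(\xi)\le\frac{2t}{d_t(\xi)}.
\end{equation}
Fix $\eta\in\R^2$ and write $\Delta(\xi)=|\nabla\phi_0(\xi+\eta)-\nabla\phi_0(\xi)|$. Consider the points with $t-1\le h(\xi)<t$ and $h(\xi+\eta)\ge h(\xi)$. At almost all of them $\Delta(\xi)\lesssim e^{-t/2}$. Also $\Delta(\xi)\lesssim t|\eta|/d_t(\xi)$; this follows from \eqref{rho} if $d_t(\xi)\ge2|\eta|$, and is trivial otherwise. The integral of $\Delta^2$ over these points is therefore
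$$
\lesssim e^{-3t/4}(t|\eta|)^{1/2}\int_{tK}d_t^{-1/2}\,d\xi\lesssim t^2e^{-3t/4}|\eta|^{1/2}.
$$
We sum over $t$, and treat the points with $h(\xi+\eta)<h(\xi)$ by interchanging $\xi$ and $\xi+\eta$. This gives $\|\Delta\|_2^2\lesssim|\eta|^{1/2}$. Since also $\|\phi_0\|_{H^1}\lesssim1$, we conclude that $\|\phi_0\|_W\lesssim\|\phi_0\|_{H^{9/8}}\lesssim1$.
\end{proof}

\section{Case $1\le p<2+n^{-2}$}

As Forelli and Rudin~\cite{FR} did for the ball, we use a pairing whose weight vanishes at the boundary.

\begin{proof}[Proof of Theorem~\ref{T3}]
Put $\zeta_\alpha=2\xi_\alpha/p$. For $x\in\Lambda$, let $T_x$ be the Fourier multiplier $e^{\zeta_\alpha\cdot x}\phi_n(\zeta_\alpha)$ on $\T^n$. For bounded compactly supported $f$, define
$$
Qf(x,\cdot)=\int_\Lambda T_{(x+y)/2}f(y,\cdot)\,w(y)^{-n}\,dy.
$$
If $f(y,\theta)=g(y)e^{i\alpha\cdot\theta}$, then
\begin{equation}\label{rankone}
Qf=\left(\phi_n(\zeta_\alpha)\int_\Lambda g(y)e^{\xi_\alpha\cdot y/p}w(y)^{-n}\,dy\right)e_\alpha.
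\end{equation}
Once $Q$ is shown to be bounded on $L^p$, this formula extends to all $g\in L^p(\Lambda)$. It then shows that $Q$ maps $L^p$ into $X^p$ and fixes each $e_\alpha\in X^p$, and the theorem follows from Lemma~\ref{L:basic}(i).

Let $0\le\e<1/n$. For $\zeta_\alpha\in D$, the norm of the rank one operator \eqref{rankone} on $L^2(w^\e)$ is
$$
\frac{Z_{-\e}(\zeta_\alpha)^{1/2}Z_{2n+\e}(\zeta_\alpha)^{1/2}}{Z_n(\zeta_\alpha)}\lesssim1
$$
by Lemma~\ref{L:moments}. Hence Parseval's formula gives
\begin{equation}\label{L2}
\|w^{\e/2}Qf\|_2\lesssim\|w^{\e/2}f\|_2.
\end{equation}

We next show that
\begin{equation}\label{L1}
\int_\Lambda w\left(\frac{x+y}2\right)^{n+1}dx\lesssim w(y)^n,\quad y\in\Lambda.
\end{equation}
In the normal position at $y$, the set $\Lambda-x/2$ contains $B(0,\frac1{4n})$ and the points $\pm x/2$. Its polar is thus contained in $\{|\xi|\le4n,\ |\xi\cdot x|\le2\}$. Therefore $w(x/2)\lesssim(1+|x|)^{-1}$, and \eqref{L1} follows. By Lemma~\ref{L:kernel} and \eqref{L1},
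$$
\|Qf\|_1\lesssim\|f\|_1\quad\text{and}\quad\|w^{-n}Qf\|_\infty\lesssim\|w^{-n}f\|_\infty.
$$

For $1\le p\le2$ we interpolate between the first of these estimates and \eqref{L2} with $\e=0$. For $p>2$, Stein's interpolation with change of weights~\cite{St}, applied to the second estimate and \eqref{L2}, yields $\|w^\gamma Qf\|_p\lesssim\|w^\gamma f\|_p$ with $\gamma=(\e-n(p-2))/p$. Since $p<2+n^{-2}$, we may choose $\e=n(p-2)$, and then $\gamma=0$.
\end{proof}

\section{Case $n=2$}

In the plane the weight $w$ satisfies the following estimate for arbitrarily small exponents.

\begin{lemma}\label{L:schur}
Let $n=2$, $0<\lambda<1$ and $0<\e<\frac12$. Then
$$
\int_\Lambda w(\lambda x+(1-\lambda)y)\,w(y)^\e\,dy\lesssim w(x)^\e,\quad x\in\Lambda.
$$
\end{lemma}

\begin{proof}
Use the normal position at $x$. By \eqref{w}, Fubini's theorem, Lemma~\ref{L:moments} and \eqref{doubling}, the integral equals
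$$
\frac12\int_De^{-h(\xi)}Z_{-\e}((1-\lambda)\xi)\,d\xi\lesssim\int_De^{-\lambda h}V^{1-\e}\,d\xi\le\sum_{t=1}^\infty e^{-\lambda(t-1)}\int_{tK}V^{1-\e}\,d\xi.
$$
Since $V(t\xi)\le V(\xi)$ for $t\ge1$, it suffices to prove that $\int_KV^{1-\e}\,d\xi\lesssim1$.

Let $\xi\ne0$ be an interior point of $K$. By \eqref{rho}, the cap $\Lambda_1(\xi)$ is contained in $\{|\xi\cdot y|\le1,\ |y|\le2/d_1(\xi)\}$. Hence
$$
V(\xi)\le\frac8{|\xi|\,d_1(\xi)}.
$$
The convex set $K_r=K\cap\overline{B(0,r)}$ has perimeter at most $2\pi r$. Its points with $d_1<\delta$ lie within distance $\delta$ of its boundary, so they have area at most $2\pi r\delta$. Thus $\int_{K_r}d_1^{\e-1}\,d\xi\lesssim r^{1+\e}$. Summing over $r=2^{2-k}$, $k\ge0$, we get
$$
\int_KV^{1-\e}\,d\xi\lesssim\sum_rr^{\e-1}r^{1+\e}\lesssim1.
$$
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T2}]
Let $1/p+1/p'=1$. By Lemma~\ref{L:basic}(i), it suffices to bound the operator $P$ defined like $P_{p,\Omega}$, but with the sum extended over all monomials in $L^p(\Omega)$. If $f=\sum f_\alpha(y)e^{i\alpha\cdot\theta}$ is a finite sum, then
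$$
Pf(x,\theta)=\sum_\alpha e^{i\alpha\cdot\theta}\int_\Lambda e^{\xi_\alpha\cdot(x/p+y/p')}\phi_0(\xi_\alpha)f_\alpha(y)\,dy.
$$
Minkowski's inequality and Lemma~\ref{L:kernel} yield
$$
\|Pf(x,\cdot)\|_{L^p(\T^2)}\lesssim\int_\Lambda w\left(\frac xp+\frac y{p'}\right)\|f(y,\cdot)\|_{L^p(\T^2)}\,dy.
$$
Choose $\delta>0$ with $\delta\max\{p,p'\}<\frac12$. Lemma~\ref{L:schur}, applied with $(\lambda,\e)=(1/p,\delta p')$ and with $(\lambda,\e)=(1/p',\delta p)$, gives the two hypotheses of Schur's test for the function $w^\delta$. Hence $\|Pf\|_p\lesssim\|f\|_p$. Since $P$ maps into $X^p$ and fixes each $e_\alpha\in X^p$, the proof is complete.
\end{proof}

\section{Case $n\ge3$ and $p>\frac{3n-2}{n-2}$}

We begin with a consequence of averaging over rotations. Let $X$ be the closed span in $L^p(\Lambda\times\T^n)$ of a family of non-zero functions $e_\alpha=r_\alpha(x)e^{i\alpha\cdot\theta}$, indexed by a subset of $\Z^n$. The coefficients of $F\in X$ are defined by
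\begin{equation}\label{coefficient}
\int_{\T^n}e^{i\alpha\cdot\theta}R_{-\theta}F\,d\theta=\widehat F(\alpha)e_\alpha.
\end{equation}

\begin{lemma}\label{L:average}
Let $2<p<\infty$, and let $S:X\to L^p(\nu)$ and $T:L^p(\nu)\to X$ satisfy $TS=I$, $\|S\|\le1$ and $\|T\|\le M$. Let $E_1,\dots,E_J$ be non-empty finite sets of indices, with $N_1,\dots,N_J$ elements, and put $F_j=N_j^{-1}\sum_{\alpha\in E_j}e_\alpha$. Assume that for some $A,\beta>0$,
\begin{itemize}
\item[(i)] $\sum_{\alpha\in E_j}|\widehat F(\alpha)|^2\le\beta^2\|F\|_p^2$ for all $F\in X$ and all $j$;
\item[(ii)] $\big\|\big(\sum_jN_j^{-1}\sum_{\alpha\in E_j}|e_\alpha|^2\big)^{1/2}\big\|_p\le AJ^{1/p}/\beta$.
\end{itemize}
Then there exists $F$ in the span of $\{e_\alpha:\alpha\in\bigcup_jE_j\}$ such that
$$
\|F\|_p^p\le M^p\sum_j\|F_j\|_p^p\quad\text{and}\quad\sum_\alpha\widehat F(\alpha)\ge cJ,
$$
where $c=c(p,A,M)>0$.
\end{lemma}

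\begin{proof}
Let $u_\alpha=Se_\alpha$, and define $v_\alpha\in L^{p'}(\nu)$ by $\int gv_\alpha\,d\nu=\widehat{Tg}(\alpha)$ for $g\in L^p(\nu)$. Put
$$
\varphi_j=\frac1{N_j}\sum_{\alpha\in E_j}u_\alpha v_\alpha,\qquad
a_j^2=\frac1{N_j}\sum_{\alpha\in E_j}|u_\alpha|^2,\qquad
b_j^2=\frac1{N_j}\sum_{\alpha\in E_j}|v_\alpha|^2.
$$
Then $\int\varphi_j\,d\nu=1$ and $|\varphi_j|\le a_jb_j$. Khintchine's inequality and (ii) give $\|(\sum_ja_j^2)^{1/2}\|_p\lesssim AJ^{1/p}/\beta$. The same inequality and (i) give
$$
\|b_j\|_{p'}\lesssim N_j^{-1/2}\max_\pm\Big\|\sum_{\alpha\in E_j}\pm v_\alpha\Big\|_{p'}\le M\beta.
$$
Define $r$ by $\frac1r=\frac12+\frac1{p'}$, and note that $r<1$. H\"older's inequality, used twice, yields
$$
\int\Big(\sum_j|\varphi_j|^r\Big)^{1/r}d\nu\le\int\Big(\sum_ja_j^2\Big)^{1/2}\Big(\sum_jb_j^{p'}\Big)^{1/p'}d\nu\lesssim AMJ.
$$
On the other hand,
$$
J\le\int\sum_j|\varphi_j|\,d\nu\le\Big(\int\max_j|\varphi_j|\,d\nu\Big)^{1-r}\Big(\int\Big(\sum_j|\varphi_j|^r\Big)^{1/r}d\nu\Big)^r.
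$$
It follows that $\int\max_j|\varphi_j|\,d\nu\ge cJ$.

Choose disjointly supported functions $\chi_j$ with $|\chi_j|\le1$ and $\sum_j\chi_j\varphi_j=\max_j|\varphi_j|$, and set
$$
F=\int_{\T^n}R_{-\theta}T\Big(\sum_j\chi_jSR_\theta F_j\Big)\,d\theta.
$$
The bound for $\|F\|_p$ follows from the disjointness of the supports. By \eqref{coefficient},
$$
F=\sum_j\frac1{N_j}\sum_{\alpha\in E_j}\Big(\int\chi_ju_\alpha v_\alpha\,d\nu\Big)e_\alpha.
$$
Hence the sum of the coefficients of $F$ is $\int\max_j|\varphi_j|\,d\nu\ge cJ$.
\end{proof}

The sets $E_j$ will be adapted to the light cone
$$
\Gamma=\{y=(y',y_n)\in\R^{n-1}\times\R:y_n<-|y'|\}.
$$
For a unit vector $\tau\in\R^{n-1}$ we use the orthonormal coordinates $(y_-,y_+,y^\perp)$, where $y_\pm=(-y_n\pm\tau\cdot y')/\sqrt2$ and $y^\perp$ is the component of $y'$ orthogonal to $\tau$. Then $\Gamma=\{y_->0,\ 2y_-y_+>|y^\perp|^2\}$. For $0<s<1$, the map
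$$
g_{\tau,s}(y_-,y_+,y^\perp)=(y_-,s^{-2}y_+,s^{-1}y^\perp)
$$
is symmetric, preserves $\Gamma$, has determinant $s^{-n}$, and has a contractive inverse.

\begin{lemma}\label{L:overlap}
Let $n\ge3$, $p>2$ and $0<\mu<\min\{n-2,\frac{2n}{p-2}\}$. For $0<s<1$, let $\tau_1,\dots,\tau_J$ be a maximal $s^{\mu/(n-2)}$-separated set of unit vectors in $\R^{n-1}$. Put $g_j=g_{\tau_j,s}$ and
$$
\Sigma(y)=\sum_{j=1}^J\exp\left(-\frac{|g_j^{-1}y|}{2p}\right).
$$
Then $J\asymp s^{-\mu}$ and $\int_\Gamma\Sigma^{p/2}\,dy\lesssim Js^{-n}$.
\end{lemma}

\begin{proof}
The first assertion holds because the unit sphere of $\R^{n-1}$ has dimension $n-2$. Let $y\in\Gamma$ and write $y'=|y'|\tau$ with $|\tau|=1$. Then
$$
\sqrt2\,|g_j^{-1}y|\ge|y_n|-|y'|\,\tau\cdot\tau_j\ge\tfrac12|y_n|(1-\tau\cdot\tau_j)=\tfrac14|y_n||\tau-\tau_j|^2.
$$
The separation of the $\tau_j$ now gives $\Sigma(y)\lesssim1+J|y_n|^{-(n-2)/2}$. Since also $\Sigma\le J$ and $\mu<n-2$, we obtain
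$$
\Sigma(y)\lesssim1+J|y_n|^{-\mu/2}\lesssim1+(s^2|y_n|)^{-\mu/2}.
$$
In the coordinates associated with $\tau_j$ we have $\sqrt2\,|y_n|\ge y_+$, and therefore $\Sigma(g_jy)\lesssim1+y_+^{-\mu/2}$ on $\Gamma$. Write $\Sigma^{p/2}=\Sigma\cdot\Sigma^{p/2-1}$ and change variables in each term of the first factor. This gives
$$
\int_\Gamma\Sigma^{p/2}\,dy\lesssim Js^{-n}\int_\Gamma e^{-|y|/(2p)}\left(1+y_+^{-\mu(p-2)/4}\right)dy.
$$
Integration in $y^\perp$ contributes a factor $\lesssim(y_-y_+)^{(n-2)/2}$. The last integral is thus finite, because $\mu(p-2)/4<n/2$.
\end{proof}

We say that convex sets $\Lambda^{(k)}$ converge to $\Gamma$ if each compact subset of $\Gamma$ is eventually contained in $\Lambda^{(k)}$, and each compact set disjoint from $\overline\Gamma$ is eventually disjoint from $\Lambda^{(k)}$. In this case
\begin{equation}\label{tail}
\Lambda^{(k)}\subset\{y:y_n\le1-|y|/2\}\quad\text{for all large }k.
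\end{equation}
Indeed, suppose that points $y^k\in\Lambda^{(k)}$ violate this for infinitely many $k$. They have no finite limit point, because such a point would belong to $\overline\Gamma=\{y_n\le-|y|/\sqrt2\}$. So we may assume that $|y^k|\to\infty$ and $y^k/|y^k|\to u$, where $u_n\ge-\frac12$. By convexity $(0,-1)+tu\in\overline\Gamma$ for all $t>0$. Hence $u\in\overline\Gamma$, which is a contradiction.

\begin{proposition}\label{P:cone}
Let $n\ge3$ and $\frac{3n-2}{n-2}<p<\infty$. Assume that there exist $x^k\in\R^n$ and invertible matrices $L_k$, with $\|L_k\|\to0$, such that the sets $\Lambda^{(k)}=\{y:x^k+L_ky\in\Lambda\}$ converge to $\Gamma$. Then $A^p(\Omega)$ is not isomorphic to a complemented subspace of any space $L^p(\nu)$.
\end{proposition}

\begin{proof}
Suppose the contrary. Then the identity of $A^p(\Omega)$ factors as in Lemma~\ref{L:average} for some $M$. The hypothesis on $p$ allows us to fix $\mu$ with
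$$
\frac{2n}{p-1}<\mu<\min\left\{n-2,\frac{2n}{p-2}\right\}.
$$
Let $0<s<1$, and take $J$, $g_j$ and $\Sigma$ from Lemma~\ref{L:overlap}. Below, $k$ is sufficiently large in terms of $s$, and the implied constants depend only on $n$, $p$, $\mu$ and $M$.

By Lemma~\ref{L:basic}(i) and the substitution $x=x^k+L_ky$, the space $A^p(\Omega)$ is isometric to the closed span $X\subset L^p(\Lambda^{(k)}\times\T^n)$ of the $p$-integrable functions among
$$
e_\alpha(y,\theta)=e^{\eta_\alpha\cdot y/p}e^{i\alpha\cdot\theta},\qquad\eta_\alpha=L_k^t\xi_\alpha.
$$
The points $\eta_\alpha$ form a translate of the lattice $pL_k^t\Z^n$. This lattice has density $\kappa=|\det(pL_k)|^{-1}$, and the diameter of its fundamental cell tends to zero. Hence the sets
$$
E_j=\left\{\alpha\in\Z^n:|g_j\eta_\alpha-(0,1)|\le\tfrac14\right\}
$$
have $N_j\asymp\kappa s^n$ elements. For $\alpha\in E_j$ we have $|\eta_\alpha|\le2$ and $|\eta_\alpha\cdot g_jy-y_n|\le|y|/4$ for all $y\in\R^n$. Since $g_j^{-1}\Lambda^{(k)}$ converges to $\Gamma$, \eqref{tail} gives
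\begin{equation}\label{upper}
|e_\alpha(y,\theta)|^p\le\exp\left(1-\frac{|g_j^{-1}y|}4\right),\quad y\in\Lambda^{(k)},\quad\alpha\in E_j.
\end{equation}
In particular, these functions belong to $X$.

We verify the hypotheses of Lemma~\ref{L:average}. Let $B\subset\Gamma$ be the closed unit ball centered at $(0,-2)$. Then $B$ and all the sets $g_jB$ lie in $\Lambda^{(k)}$, and $|e_\alpha|\gtrsim1$ on $g_jB\times\T^n$ for $\alpha\in E_j$. Bessel's inequality yields
$$
\|F\|_p^p\ge\int_{g_jB}\|F(y,\cdot)\|_{L^2(\T^n)}^p\,dy\gtrsim s^{-n}\Big(\sum_{\alpha\in E_j}|\widehat F(\alpha)|^2\Big)^{p/2},\quad F\in X.
$$
Thus (i) holds with $\beta\asymp s^{n/p}$. By \eqref{upper}, the $p$th power of the left side of (ii) is $\lesssim\int_{\Lambda^{(k)}}\Sigma^{p/2}\,dy$. As $k\to\infty$, this integral tends to $\int_\Gamma\Sigma^{p/2}\,dy$ by dominated convergence. So Lemma~\ref{L:overlap} gives (ii) with $A\lesssim1$.

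Let $F$ be the function provided by Lemma~\ref{L:average}. By \eqref{upper} and Parseval's formula,
$$
\|F_j(y,\cdot)\|_p^p\le\|F_j(y,\cdot)\|_\infty^{p-2}\|F_j(y,\cdot)\|_2^2\lesssim N_j^{-1}e^{-|g_j^{-1}y|/4}.
$$
Therefore
\begin{equation}\label{above}
\|F\|_p^p\lesssim\sum_js^{-n}N_j^{-1}\asymp\kappa^{-1}Js^{-2n}.
\end{equation}

To estimate $\|F\|_p$ from below, fix $y\in B$ and put $H=F(y,\cdot)$. The entire function
$$
\Phi(\zeta)=\sum_\alpha\widehat F(\alpha)e^{(1-\zeta)\eta_\alpha\cdot y/p}
$$
has exponential type at most $2|y|/p\le3$, and $|\Phi(it)|=|H(-tL_ky)|$ for real $t$. The Phragm\'en--Lindel\"of principle gives $J\lesssim\Phi(1)\le e^3\|H\|_\infty$. Let $m$ be the least integer with $2m\ge p$. Since $|\eta_\alpha|\le2$ on the spectrum of $H$, the number of frequencies of $H^m$ is $\lesssim\kappa$. Hence
$$
\|H\|_\infty^{2m}\lesssim\kappa\|H^m\|_2^2\le\kappa\|H\|_\infty^{2m-p}\|H\|_p^p,
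$$
and so $\|H\|_p^p\gtrsim\kappa^{-1}J^p$. Integration over $B$ yields $\|F\|_p^p\gtrsim\kappa^{-1}J^p$.

Together with \eqref{above}, this gives $J^{p-1}s^{2n}\lesssim1$. But $J\asymp s^{-\mu}$ and $\mu(p-1)>2n$, so we reach a contradiction as $s\to0$.
\end{proof}

It remains to place a sequence of ever flatter smoothed cones in the boundary of one smooth convex domain.

\begin{proof}[Proof of Theorem~\ref{T1}]
Let $d=n-1\ge2$, and let $\one$ now denote $(1,\dots,1)\in\R^d$. Take a convex $\chi\in C^\infty(\R)$ which vanishes on $(-\infty,-\frac14]$, has $\chi'>0$ on $(-\frac14,\infty)$, and satisfies $\chi'(0)=1$. For $k\ge1$ and $v,t\in\R^d$, define
$$
q_k(v)=\one\cdot v+\tfrac12\sqrt{|v|^2+k^{-4}},\qquad\psi_k(t)=\chi\big(q_k(4^kt-\one)\big).
$$
Each $q_k$ is convex with $\partial_jq_k\ge\frac12$. Hence $\psi_k$ is smooth, convex and non-decreasing in each variable. Moreover, $q_k(-\frac23\one)\le-\frac23d+\frac13\sqrt d+\frac12<-\frac14$, and therefore
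\begin{equation}\label{vanish}
\psi_k(t)=0\quad\text{if }\ \max_jt_j\le4^{-k}/3.
\end{equation}
Choose inductively numbers $0<\e_k\le k^{-2}$ so small that $\psi=\sum_k\e_k\psi_k$ converges locally uniformly together with all its derivatives, and that
\begin{equation}\label{small}
\sum_{l>k}\e_l\psi_l\le\e_kk^{-2}\quad\text{on }[0,1]^d,\qquad k\ge1.
\end{equation}
Define
$$
\Omega=\left\{z\in\C^n:|z_n|^2+\psi(|z_1|^2,\dots,|z_d|^2)<1\right\}.
$$
Since $\psi$ is convex and non-decreasing in each variable, the function on the left is smooth and convex in $\C^n$. It vanishes at the origin and tends to infinity with $|z|$. Hence $\Omega$ is a bounded convex complete Reinhardt domain with $C^\infty$ boundary. All first partial derivatives of $\psi$ are positive on $[0,\infty)^d\setminus\{0\}$, so $\partial\Omega$ is strongly convex outside the circle $\{z_1=\dots=z_d=0,\ |z_n|=1\}$.

Consider the affine changes of variables
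$$
2x'=-k\log4\cdot\one+\frac{y'}k,\qquad 2x_n=\e_k\left(-\chi(0)-\frac{\one\cdot y'}k+\frac{y_n}{2k}\right),
$$
whose linear parts tend to zero. Let $y$ stay in a bounded set and let $k\to\infty$. The point $t=(e^{2x_1},\dots,e^{2x_d})$ satisfies $4^kt-\one=y'/k+O(k^{-2})$. By \eqref{vanish}, $\psi_l(t)=0$ for all $l<k$ once $k$ is large. Hence \eqref{small} gives
$$
\psi(t)=\e_k\left(\chi(0)+\frac{\one\cdot y'}k+\frac{|y'|}{2k}+O(k^{-2})\right).
$$
The point $x$ belongs to $\Lambda$ if and only if $2x_n<\log(1-\psi(t))=-\psi(t)+O(\e_k^2)$. Since $\e_k\le k^{-2}$, this condition reads
$$
y_n<-|y'|+O(1/k).
$$
Thus the sets $\Lambda^{(k)}$ converge to $\Gamma$, and Proposition~\ref{P:cone} completes the proof.
\end{proof}

\end{document}
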